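\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\gdiff}{\mathrm{GDiff}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sX}{\mathsf X}
\newcommand{\sV}{\mathsf V}
\newcommand{\sK}{\mathsf K}
\newcommand{\sD}{\mathsf D}
\newcommand{\Y}{\mathcal Y}

\title{An Ebin--Marsden theorem for generalized fluid flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

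\begin{document}
\maketitle

\begin{abstract}
Multiphase and generalized fluid flows are geodesics on a groupoid of diffeomorphisms, but their Cauchy problem is ill posed in Sobolev spaces. We prove that their two-point problem is locally well posed. On any closed Riemannian manifold, and for finitely many phases or a continuum of them, every configuration near the identity is reached by a unique shortest path. This path is a strong solution of the generalized Euler equations and has the Sobolev regularity of its endpoints. No analyticity or stability condition is needed. Smooth endpoints at distance $\eps$ are joined by a geodesic with at least $c/\eps$ derivatives, and this order is sharp even for analytic endpoints. Finally, by prescribing endpoints instead of initial velocities, we show that every smooth periodic solution of the hydrostatic Euler equations is, for a short time, a limit of exact Euler flows in thin domains.
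\end{abstract}

\tableofcontents

\section{Introduction}

In Arnold's description \cite{Arn}, an ideal fluid filling a closed Riemannian manifold $M$ moves along a geodesic of the $L^2$-metric on the group of volume-preserving diffeomorphisms. Ebin and Marsden \cite{EM} proved that on the Sobolev completions of this group the exponential map exists and is a local diffeomorphism. Their theorem has two halves. Every initial velocity launches a geodesic, and every configuration near the identity is the endpoint of a geodesic. A criterion of Brenier \cite{Br89} can then be used to show that the latter geodesic is a shortest path; for the torus see the recent work \cite{DHM}.

Far from the identity a shortest path need not exist \cite{Sh}. This led Brenier \cite{Br89,Br97,Br99} to \emph{generalized flows}, in which phases labelled by the points $a$ of a probability space $A$ move through one another under a common pressure:
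\begin{equation}\label{eq:gf}
\partial_tu_a+\nabla_{u_a}u_a=-\nabla p,\qquad
\partial_t\rho_a+\dv(\rho_au_a)=0,\qquad \int_A\rho_a\,da=1 .
\end{equation}
For finite $A$ these are the equations of multiphase fluids, or homogenized vortex sheets. Izosimov and Khesin \cite{IK} identified \eqref{eq:gf} as the geodesic equation on a groupoid $\gdiff(M)$. The first open problem of their paper asks for an extension of the Ebin--Marsden theory to this groupoid, in Sobolev or in tame Fr\'echet spaces.

The first half of that theory has no such extension in general. The Cauchy problem for \eqref{eq:gf} can be solved for analytic data \cite{Gr96}, but it is ill posed in Sobolev spaces near every unstable homogeneous state \cite{HKN,Bar1}. Any finite superposition of two or more distinct uniform streams is such a state \cite{Bar1}. In this paper we prove that the second half extends to an arbitrary set of phases in Sobolev spaces, and that it fails in the Fr\'echet category.

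\subsection{Shortest paths on the groupoid}

An element of $\gdiff(M)$ is a triple $(\phi;\rho^0,\rho^1)$. Here $\rho^0,\rho^1$ are families of positive densities with $\int_A\rho^i_a\,da=1$, and $\phi=(\phi_a)$ is a family of diffeomorphisms with $\phi_{a*}\rho^0_a=\rho^1_a$. Sobolev norms of families are taken in mean square over $A$, and $C^k$ norms uniformly over $A$.

\begin{theorem}[= Theorem \ref{thm:main}]\label{thm:A}
Let $s>\dim M/2+4$ be an even integer. Suppose that $\phi$ is bounded in $H^s$, $\rho^0$ in $H^{s-1}$, and $\log\rho^0$ in $C^1$. If $\phi$ is sufficiently $C^2$-close to the identity, then it is joined to the identity by a strong solution of \eqref{eq:gf} whose configurations and densities stay bounded in $H^s$ and $H^{s-1}$. This solution is the unique minimizer of the action among all of Brenier's relaxed flows, and it depends on $\phi$ in a Lipschitz way in $L^2$.
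\end{theorem}

Thus the groupoid has a Riemannian logarithm although it has no exponential map. The constants do not depend on $A$, and the velocity distribution may be arbitrarily unstable.

The variational theory provides weak minimizers for arbitrary endpoints on the torus. Their pressure lies in $L^2_{\rm loc}(BV)$ \cite{Br99,AF08} and depends H\"older continuously on the endpoints in a weak norm \cite{Bar2}. Minimizers need not be unique \cite{BFS}, and for rough endpoints the pressure need not be $C^1$ \cite{Br13}. For a related scalar two-phase problem, partial regularity is studied in \cite{GHK}. To our knowledge, once there are two or more phases, no neighborhood of the identity was known in which the minimizers are regular.

\subsection{How smooth is a short geodesic?}

For a single phase, smooth nearby endpoints are joined by a smooth geodesic. For several phases the answer is different.

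\begin{theorem}[= Corollary \ref{cor:smooth} and Example \ref{ex}]\label{thm:B}
In the setting of Theorem \ref{thm:A}, let the endpoints be $C^\infty$ and let $\phi$ be at $C^2$-distance at most $\eps$ from the identity. Then the geodesic and its pressure are of class $C^k$ for $k\le c/\eps-C$. On a flat torus of any dimension, for two phases and every small $\eps$, there are real-analytic endpoints of this kind whose pressure is not of class $C^k$ for $k\ge C/\eps$.
\end{theorem}

So the guaranteed number of derivatives is inversely proportional to the distance. In particular, no $C^\infty$-neighborhood of the identity consists of endpoints of smooth shortest paths. An analogous picture is known for geodesics between K\"ahler potentials \cite{CFH,Hu}. We borrow from \cite{LV,Hu} the idea of finding an obstruction in the Taylor coefficients at a stationary point.

\subsection{Generalized flows as limits of classical ones}

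Generalized flows on $\T^d$ with a one-dimensional set of phases are the hydrostatic Euler equations on $\T^{d+1}$ in other variables \cite{Br08}. The latter arise formally from the Euler equations in a layer of thickness $\nu\to0$. For Sobolev data this limit was justified in two dimensions under the Rayleigh convexity condition \cite{Gr99,Br03,MW}, and for prescribed initial data it can fail without that condition \cite{Gr99}. The obstruction disappears if one prescribes endpoints.

\begin{theorem}[= Theorem \ref{thm:thin}]\label{thm:C}
Every smooth hydrostatic flow on $\T^d\times\T$ is, on a short time interval independent of $\nu$, within $O(\nu^2)$ of an exact Euler flow in the layer of thickness $\nu$ with the same initial and final configurations.
\end{theorem}

\subsection{Structure of the paper}

Section \ref{sec:particles} treats particles in a given pressure field. Section \ref{sec:energy} contains the main estimate. The top-order derivatives of a flow are encoded in a displacement field whose squared norm is almost convex in time. The field is chosen so that the pressure, which is responsible for the loss of derivatives, appears only through a term with a favorable sign. This is a higher-order relative of Brenier's translation argument \cite{Br99} and of the convexity of entropy \cite{Lav}. In Section \ref{sec:exist} we construct the pressure by maximizing the dual functional over a small ball and showing that the maximum is interior. Sections \ref{sec:two} and \ref{sec:thin} prove the negative part of Theorem \ref{thm:B} and Theorem \ref{thm:C}. Section \ref{sec:open} lists what remains open.

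\section{Particles in a prescribed pressure field}\label{sec:particles}

\subsection{The setting}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$, isometrically embedded in a Euclidean space. Maps into $M$ are treated as vector-valued functions. For a measurable family $f=(f_a)_{a\in A}$ we put
\[
\|f\|_k^2=\int_A\|f_a\|_{H^k}^2\,da,\qquad |f|_k=\operatorname*{ess\,sup}_{a\in A}\|f_a\|_{C^k},\qquad \iint f=\int_A\int_Mf_a\,\vol\,da .
\]
In Sections \ref{sec:particles}--\ref{sec:exist} the constants $c,C$ depend only on $M$ and on the number $R$ introduced below. Constants that also depend on a Sobolev index $s$ are written $C_s$. Throughout, $w(t)=t(1-t)$.

We use the Moser estimates, which follow from the Gagliardo--Nirenberg inequalities (see \cite[Ch.~13]{Tay}). The first is
\begin{equation}\label{eq:moser}
\|\nabla^jf\otimes\nabla^kg\|_{L^2}\le C_{j+k}\big(\|f\|_{L^\infty}\|g\|_{H^{j+k}}+\|g\|_{L^\infty}\|f\|_{H^{j+k}}\big).
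\end{equation}
Next, $\|f\circ g\|_{H^k}\le C_k\|f\|_{C^k}(1+\|g\|_{H^k})$ for maps $g$ bounded in $C^1$. Finally, for diffeomorphisms $g$ with $g$ and $g^{-1}$ bounded in $C^1$,
\begin{equation}\label{eq:comp}
\|g^{-1}\|_{H^k}\le C_k(1+\|g\|_{H^k}),\qquad
\|f\circ g\|_{H^k}\le C_k\big(\|f\|_{H^k}+\|f\|_{C^1}\|g\|_{H^k}\big).
\end{equation}

\begin{definition}
Let $(\phi;\rho^0,\rho^1)\in\gdiff(M)$. A \emph{geodesic} from the identity to $\phi$ is a family of diffeomorphisms $X_a(t)$, $t\in[0,1]$, with $X_a(0)=\id$, $X_a(1)=\phi_a$ and $\int_AX_a(t)_*\rho^0_a\,da=1$, whose trajectories all solve Newton's equation
\begin{equation}\label{eq:newton}
\nabla_t\dot\gamma=-\nabla p(t,\gamma)
\end{equation}
with one function $p$. Then $u_a=\dot X_a\circ X_a^{-1}$ and $\rho_a=X_{a*}\rho^0_a$ solve \eqref{eq:gf}.

A \emph{relaxed flow} with these endpoints is a measure $\mathbf P$ on paths $\omega\colon[0,1]\to M$ such that $\omega(t)$ has law $\vol$ for every $t$, and $(\omega(0),\omega(1))$ has law $\int_A(\id,\phi_a)_*(\rho_a^0\vol)\,da$. Its \emph{action} is $\int\!\int_0^1\frac12|\dot\omega|^2\,dt\,d\mathbf P$.
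\end{definition}

Every path in the groupoid from the identity to $\phi$ defines a relaxed flow with the same action, namely the law of its trajectories.

\subsection{Short trajectories}

For $p\in L^1(0,1;C^3(M))$ and a path $\omega$ set
\[
\delta_p=\int_0^1\|p(t)\|_{C^3}\,dt,\qquad \mathcal A_p(\omega)=\int_0^1\Big(\tfrac12|\dot\omega|^2-p(t,\omega)\Big)dt .
\]
Part 3 of the next lemma is a form of Brenier's criterion \cite{Br89}.

\begin{lemma}\label{lem:ode}
There are $r_*,\delta>0$ with the following properties. If $\delta_p\le\delta$ and $(x,z)\in\Omega:=\{\operatorname{dist}(x,z)\le r_*\}$, then \eqref{eq:newton} has exactly one solution $\gamma=\Gamma_p(\cdot,x,z)$ from $x$ to $z$ with initial speed at most $2r_*$. Moreover:
\begin{enumerate}
\item $\|\Gamma_p-\Gamma_0\|_{C^2(\Omega)}+\|\dot\Gamma_p-\dot\Gamma_0\|_{C^2(\Omega)}\le C\delta_p$ for all $t$. If $p\in L^1(0,1;C^{k+1})$, then $\Gamma_p,\dot\Gamma_p\in C([0,1];C^k(\Omega))$.
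\item There is a function $\kappa(t)$, independent of $(x,z)$, with $\int_0^1\kappa\le\frac12$ and
\begin{equation}\label{eq:calib}
\big|\ddot\gamma\cdot(y-\gamma)+p(t,y)-p(t,\gamma)\big|\le\kappa(t)\,|y-\gamma|^2\qquad\text{for all }y\in M .
\end{equation}
\item $\gamma$ is the unique minimizer of $\mathcal A_p$ among all paths from $x$ to $z$.
\item If $\delta_{p_j}\le\delta$, the functions $\|p_j(t)\|_{C^3}$ are equi-integrable, and $p_j\to p$ weakly in $L^1(0,1;C^3)$, then $\Gamma_{p_j}(\cdot,x,z)\to\gamma$ in $C^1[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $r_*$ the map $(x,V)\mapsto(x,\exp_xV)$ is a diffeomorphism of $\{|V|\le3r_*\}$ onto a neighborhood of $\Omega$. By Gronwall's lemma, the flow of \eqref{eq:newton} on this set differs from the geodesic flow by $O(\delta_p)$ in $C^2$. It is of class $C^k$ if $p\in L^1(0,1;C^{k+1})$. The inverse function theorem gives existence, uniqueness and part 1.

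In the ambient space \eqref{eq:newton} reads $\ddot\gamma=-\nabla p+\mathrm{II}(\dot\gamma,\dot\gamma)$, where $\mathrm{II}$ is the second fundamental form. The component of the chord $y-\gamma$ normal to $M$ at $\gamma$ is $O(|y-\gamma|^2)$. Taylor's formula therefore gives \eqref{eq:calib} with $\kappa=C(r_*^2+\|p(t)\|_{C^2})$, and we take $r_*,\delta$ small.

If $\omega$ has the same endpoints as $\gamma$, then $\sup|\omega-\gamma|^2\le\frac14\int|\dot\omega-\dot\gamma|^2$. Integrating by parts, we get
\[
\mathcal A_p(\omega)-\mathcal A_p(\gamma)=\int_0^1\Big(\tfrac12|\dot\omega-\dot\gamma|^2-\ddot\gamma\cdot(\omega-\gamma)-p(t,\omega)+p(t,\gamma)\Big)dt\ge\tfrac14\int_0^1|\dot\omega-\dot\gamma|^2dt ,
\]
which is part 3.

In part 4 the accelerations are equi-integrable, so the curves are precompact in $C^1[0,1]$. The Lipschitz constants of $\nabla p_j$ are bounded in $L^1(0,1)$. Hence, in the integrated form of \eqref{eq:newton}, we may replace the argument of $\nabla p_j$ by a limit curve and then use weak convergence. Every limit curve thus solves \eqref{eq:newton} with initial speed at most $2r_*$, and so equals $\gamma$.
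\end{proof}

Suppose now that
\begin{equation}\label{eq:small}
|\log\rho^0|_1\le R,\qquad |\phi-\id|_2\le\eps,\qquad\delta_p\le\eps,
\end{equation}
with $\eps$ small. Define the flow driven by $p$ by
\begin{equation}\label{eq:flow}
X_a(t,x)=\Gamma_p(t,x,\phi_a(x)),\qquad Y_a=X_a^{-1},\qquad u_a=\dot X_a\circ Y_a,\qquad\rho_a=X_{a*}\rho_a^0 .
\end{equation}
Since $\Gamma_0$ is smooth and $\Gamma_0(t,x,x)=x$, part 1 of the lemma shows that the $X_a(t)$ are indeed diffeomorphisms and that, for all $t$,
\begin{equation}\label{eq:low}
|X-\id|_2+|Y-\id|_2+|u|_2+|\rho-\rho^0|_0\le C\eps,\qquad|\log\rho|_1\le C .
\end{equation}
The first two equations of \eqref{eq:gf} hold, but the total density $\bar\rho=\int_A\rho_a\,da$ need not equal $1$. Differentiating $\iint\chi(X)\rho^0$ twice in $t$ for a test function $\chi$ gives
\begin{equation}\label{eq:second}
\partial_t^2\bar\rho=\dv\dv S+\dv(\bar\rho\nabla p),\qquad S=\int_A\rho_a\,u_a\otimes u_a\,da .
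\end{equation}

\section{Convexity and Sobolev estimates}\label{sec:energy}

Let $s_0$ be the smallest even integer greater than $d/2+4$. In this section $s=2n\ge s_0$ and $L=\Delta^n$. Here $\Delta=\dv\nabla$ on functions, and on vector fields $\Delta$ is the Hodge Laplacian with the same sign. Thus $L$ commutes with gradient and divergence.

\subsection{The Leibniz rule}

For a vector field $u$, a function $\rho$, and a function or vector field $f$, define
\[
G(\rho,u)=L(\rho u)-uL\rho-\rho Lu,\qquad H(u,f)=\nabla_uLf+\nabla_{Lu}f-L\nabla_uf .
\]

\begin{lemma}\label{lem:leibniz}
With $C$ independent of $s$,
\begin{align*}
\|G\|_{L^2}&\le Cs\|u\|_{C^1}\|\nabla\Delta^{n-1}\rho\|_{L^2}+C_s\big(\|u\|_{C^2}\|\rho\|_{H^{s-2}}+\|\rho\|_{C^1}\|u\|_{H^{s-1}}\big),\\
\|H\|_{L^2}&\le Cs\|u\|_{C^1}\|Lf\|_{L^2}+C_s\big(\|u\|_{C^2}\|f\|_{H^{s-1}}+\|f\|_{C^2}\|u\|_{H^{s-1}}\big).
\end{align*}
\end{lemma}

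\begin{proof}
Interchanging two covariant derivatives, or replacing $\Delta$ by the trace of $\nabla^2$, produces terms whose total order is lower by at least two. Up to such terms we may use the Euclidean Leibniz rule.

It follows that $G$ equals $s\nabla_{\nabla\Delta^{n-1}\rho}\,u$ plus contractions of $\nabla^j\rho\otimes\nabla^ku$ with smooth tensors, where $j\le s-2$, $k\le s-1$ and $j+k\le s$. If $j=0$ or $k\le1$, we estimate that factor in $L^\infty$. Otherwise we apply \eqref{eq:moser} to $\nabla\rho$ and $\nabla^2u$.

In the same way, $H$ equals $-s$ times a contraction of $\nabla u\otimes\nabla^2\Delta^{n-1}f$, plus terms $\nabla^ju\otimes\nabla^kf$ with $j,k\le s-1$ and $j+k\le s+1$. For the first term use $\|\nabla^2g\|_{L^2}\le C(\|\Delta g\|_{L^2}+\|g\|_{L^2})$ with $g=\Delta^{n-1}f$. In the others, estimate a factor of order at most one in $L^\infty$ if there is one. Otherwise apply \eqref{eq:moser} to $\nabla^2u$ and $\nabla^2f$.
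\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{prop:apriori}
There is $c>0$ with the following property. Assume \eqref{eq:small}, $s\eps\le c$, and $\sD:=1+\|\phi\|_s+\|\rho^0\|_{s-1}<\infty$. Assume also that $p\in L^1(0,1;C^k)$ for every $k$, and that the flow \eqref{eq:flow} satisfies
\begin{equation}\label{eq:sign}
\int_M\bar\rho\,L^2p\le0\qquad\text{for a.e. }t .
\end{equation}
Then
\begin{equation}\label{eq:apriori}
\sup_t\big(\|X\|_s+\|\rho\|_{s-1}\big)+\Big(\int_0^1w\,\|u\|_s^2\,dt\Big)^{1/2}\le C_s\sD .
\end{equation}
\end{proposition}

The point is that the bound does not involve the higher norms of $p$.

\begin{proof}
We omit the index $a$ and write $D=\partial_t+\nabla_u$ and $\theta=s\eps\le1$. By Lemma \ref{lem:ode} and the Moser estimates, $\|Y\|_s$, $\|u\|_s$ and $\|\rho\|_{s-1}$ are bounded in time, with a bound that for now depends on $p$. So all the quantities below are finite. The fields to which we apply $D$ lie in $L^\infty_tL^2$, and their material derivatives lie in $L^1_tL^2$. Composed with $X$ they are absolutely continuous curves in $L^2$, which justifies the product rule.

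\emph{Step 1. The displacement field.} Put $v=Lu$ and $G=G(\rho,u)$. Applying $L$ to the equations for $\rho$ and $u$, and to $DY=0$, gives
\begin{gather}
\partial_tL\rho+\dv(uL\rho)=-\dv(\rho v+G),\label{eq:Lrho}\\
Dv=-\nabla Lp+F,\qquad F:=H(u,u)-\nabla_vu,\label{eq:Lu}\\
D(LY)=H(u,Y)-\nabla_vY.\label{eq:LY}
\end{gather}
Define a vector field $\xi$ by
\begin{equation}\label{eq:xi}
X(t)^*\xi(t)=-\frac{\nabla\Delta^{n-1}\rho^0}{\rho^0}+\int_0^tX(\tau)^*\Big(v+\frac G\rho\Big)d\tau .
\end{equation}
Equivalently, $\partial_t\xi+[u,\xi]=v+G/\rho$, that is,
\begin{equation}\label{eq:Dxi}
D\xi=v+e,\qquad e:=\nabla_\xi u+G/\rho .
\end{equation}
We claim that at all times
\begin{equation}\label{eq:exact}
L\rho=-\dv(\rho\,\xi).
\end{equation}
Indeed, let $\chi=\chi_0\circ Y$ with $\chi_0$ smooth, so that $D\chi=0$. By \eqref{eq:Lrho}, the time derivative of $\int\chi L\rho$ is $\int(\rho v+G)\cdot\nabla\chi$. By \eqref{eq:xi}, this is also the time derivative of
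\[
\int\rho\,\xi\cdot\nabla\chi=\int\rho^0\,(X^*\xi)\cdot\nabla\chi_0 .
\]
The two quantities agree at $t=0$, and such functions $\chi$ are dense in $H^1$. This proves \eqref{eq:exact}. Testing it with $\Delta^{n-1}\rho$ gives
\begin{equation}\label{eq:rhoxi}
\|\nabla\Delta^{n-1}\rho\|_0\le C\|\xi\|_0 .
\end{equation}

Introduce the top-order quantities
\[
\sX=\sup_t\big(\|\xi\|_0+\|LY\|_0\big),\qquad\sV^2=\int_0^1w\,\|v\|_0^2\,dt,
\]
and the lower-order quantities
\[
\ell(t)=\|Y\|_{s-1}+\|\rho\|_{s-2}+\|u\|_{s-1},\qquad\sK^2=\int_0^1w^{1-1/s}\ell^2\,dt .
\]
Since $w^{-1+1/s}$ is integrable, $\int\ell\le C_s\sK$. Also $\int w\ell^2\le\sK^2$. Lemma \ref{lem:leibniz}, \eqref{eq:low} and \eqref{eq:rhoxi} give
\begin{equation}\label{eq:errors}
\|G\|_0+\|e\|_0+\|H(u,Y)\|_0\le C\theta\sX+C_s\ell,\qquad\|F\|_0\le C\theta\|v\|_0+C_s\ell .
\end{equation}

\emph{Step 2. The values of $\xi$ at the endpoints.} Clearly $\|\xi(0)\|_0\le C_s\sD$. Put $\zeta=LY+\nabla_\xi Y$. Since $DY=0$, we have $D(\nabla_\xi Y)=\nabla_{v+G/\rho}Y$. The terms containing $v$ cancel against \eqref{eq:LY}, and
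\[
D\zeta=H(u,Y)+\nabla_{G/\rho}Y .
\]
Integrating along trajectories and using \eqref{eq:errors}, we get
\[
\sup_t\|\zeta\|_0\le C\theta\sX+C_s(\sD+\sK).
\]
By \eqref{eq:low}, $|\nabla_\xi Y|$ is comparable to $|\xi|$. By \eqref{eq:comp}, $\|LY(1)\|_0=\|L\phi^{-1}\|_0\le C_s\sD$. Therefore
\begin{equation}\label{eq:ends}
\|\xi(1)\|_0\le C\theta\sX+C_s(\sD+\sK),\qquad\sX\le C\sup_t\|\xi\|_0+C\theta\sX+C_s(\sD+\sK).
\end{equation}

\emph{Step 3. Convexity.} Let $E=\frac12\iint\rho|\xi|^2$ and $B=\iint\rho\,\xi\cdot v$. By \eqref{eq:Dxi} and \eqref{eq:Lu},
\[
E'=B+\iint\rho\,\xi\cdot e,\qquad
B'=\iint\rho\,\big(|v|^2+e\cdot v+\xi\cdot F\big)-\iint\rho\,\xi\cdot\nabla Lp .
\]
Since $p$ is common to all phases, \eqref{eq:exact} shows that the last term, with its sign, equals $-\int_M\bar\rho\,L^2p$. This is nonnegative by \eqref{eq:sign}. Thus $|E'-B|\le e_1$ and $B'\ge\frac12\iint\rho|v|^2-e_2$, where
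\[
e_1=C\sX(\theta\sX+C_s\ell),\qquad e_2=C(\theta\sX+C_s\ell)^2+C\sX(\theta\|v\|_0+C_s\ell).
\]
Let $\mathcal G(t,\tau)=\min(t,\tau)(1-\max(t,\tau))$ be the Green function of the interval. It satisfies $0\le\mathcal G(t,\tau)\le w(\tau)$, $|\partial_\tau\mathcal G|\le1$ and $\mathcal G(\frac12,\tau)\ge\frac12w(\tau)$. In the identity
\[
E(t)=(1-t)E(0)+tE(1)+\int_0^1\partial_\tau\mathcal G(t,\tau)\,E'(\tau)\,d\tau
\]
write $E'=B+(E'-B)$ and integrate the first part by parts. This yields
\[
E(t)+\frac12\int_0^1\mathcal G(t,\tau)\iint\rho|v|^2\,d\tau\le E(0)+E(1)+\int_0^1(e_1+we_2)\,d\tau .
\]
We use this inequality for all $t$ to bound $\sup E$, and for $t=\frac12$ to bound $\sV$. Together with \eqref{eq:ends} it gives
\[
\sX^2+\sV^2\le C\theta(\sX^2+\sV^2)+C_s(\sD^2+\sK^2+\sX\sK).
\]
The first constant does not depend on $s$. So if $\theta\le c$ with $c$ small, then
\begin{equation}\label{eq:top}
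\sX+\sV\le C_s(\sD+\sK).
\end{equation}

\emph{Step 4. Lower-order terms.} By elliptic regularity, \eqref{eq:low} and \eqref{eq:rhoxi},
\[
\|Y\|_s+\|\rho\|_{s-1}\le C_s(1+\sX),\qquad\|u\|_s\le C_s(1+\|v\|_0).
\]
Interpolation with the bounded $L^2$ norms gives $\ell\le C_s(1+\sX+\|v\|_0)^{1-1/s}$. Hence $\sK\le C_s(1+\sX+\sV)^{1-1/s}$ by Jensen's inequality. Now \eqref{eq:top} and Young's inequality give $\sX+\sV\le C_s\sD$. Finally, $\|X\|_s\le C_s(1+\|Y\|_s)$ by \eqref{eq:comp}.
\end{proof}

\section{Geodesics with prescribed endpoints}\label{sec:exist}

\begin{theorem}\label{thm:main}
For every $R>0$ there are $c,C>0$, depending only on $M$ and $R$, such that the following holds. Let $(\phi;\rho^0,\rho^1)\in\gdiff(M)$ satisfy
\begin{equation}\label{eq:hyp}
|\log\rho^0|_1+\|\rho^0\|_{s_0-1}+\|\phi\|_{s_0}\le R,\qquad|\phi-\id|_2\le\eps,\qquad0<\eps\le c/s_0 .
\end{equation}
Then there is a geodesic $X$ from the identity to $\phi$, with a pressure $p$ of zero mean, which has the following properties.
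\begin{enumerate}
\item The bounds \eqref{eq:low} hold, and $\int_0^1\|p\|_{C^3}\,dt\le\eps$.
\item For every even $s$ with $s_0\le s\le c/\eps$,
\[
\sup_t\big(\|X\|_s+\|\rho\|_{s-1}\big)+\Big(\int_0^1w\|u\|_s^2\,dt\Big)^{1/2}+\int_0^1\|p\|_{H^{s-1}}\,dt\le C_s\big(1+\|\phi\|_s+\|\rho^0\|_{s-1}\big).
\]
\item The law of its trajectories is the unique relaxed flow of least action with these endpoints. In particular, $X$ is the unique action-minimizing path in the groupoid.
\item If $(\tilde\phi;\rho^0,\tilde\rho^1)$ also satisfies \eqref{eq:hyp} and $\tilde X$ is its geodesic, then for all $t$
\[
\iint|X(t)-\tilde X(t)|^2\rho^0\le2\iint|\phi-\tilde\phi|^2\rho^0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Put $m=s_0-1$, $\beta=m/s_0<1$ and $\Lambda=(-\Delta)^{1/2}$. Let $\mathcal H$ be the Hilbert space of functions $p(t,x)$ of zero spatial mean with the norm
\[
[p]^2=\int_0^1w^\beta\,\|\Lambda^mp\|_{L^2}^2\,dt .
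\]
We have $m>d/2+3$, and $w^{-\beta}$ is integrable. Hence $\delta_p\le C_0[p]$ with $C_0=C_0(M)$, and the functions $\|p(t)\|_{C^3}$ are equi-integrable on bounded subsets of $\mathcal H$. Let $V_N$ be the span of the first $N$ nonconstant eigenfunctions of $\Delta$, and let $P_N$ be the orthogonal projection onto $V_N$. Let $\mathcal H_N\subset\mathcal H$ consist of the functions with values in $V_N$.

\emph{Step 1. The dual problem on a ball.} For small $p\in\mathcal H_N$ denote the flow \eqref{eq:flow} by $X^p$ and its total density by $\bar\rho^{\,p}$. Set
\[
J(p)=\iint\mathcal A_p\big(X^p(\cdot,x)\big)\,\rho^0 .
\]
By part 3 of Lemma \ref{lem:ode}, $J$ is a minimum of continuous affine functions of $p$, so it is weakly upper semicontinuous. It therefore attains its maximum on the ball $\{[p]\le\eps/C_0\}$ of $\mathcal H_N$, at some point $p$. The same minimizing property gives, for $q\in\mathcal H_N$ and small $h$,
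\[
-h\int_0^1\!\!\int_Mq\,\bar\rho^{\,p+hq}\le J(p+hq)-J(p)\le-h\int_0^1\!\!\int_Mq\,\bar\rho^{\,p}.
\]
By part 4 of the lemma, the derivative of $J$ at $p$ is $q\mapsto-\int_0^1\!\int_Mq\bar\rho$, where $\bar\rho=\bar\rho^{\,p}$. Hence there is a multiplier $\mu\ge0$, which vanishes if $[p]<\eps/C_0$, such that
\begin{equation}\label{eq:mult}
P_N\bar\rho=-\mu\,w^\beta\Lambda^{2m}p .
\end{equation}
Consequently
\[
\int_M\bar\rho\,L^2p=-\mu\,w^\beta\|\Lambda^mLp\|_{L^2}^2\le0
\]
for every even $s$. Proposition \ref{prop:apriori} applies, and \eqref{eq:apriori} holds uniformly in $N$ and $\mu$. For $s=s_0$ it gives
\begin{equation}\label{eq:base}
\sup_t\|\rho\|_m^2+\int_0^1w\|u\|_{s_0}^2\,dt\le C .
\end{equation}

\emph{Step 2. The multiplier vanishes.} By \eqref{eq:second}, the function $g=P_N\bar\rho$ lies in $W^{2,1}(0,1;V_N)$. It vanishes at $t=0$ and $t=1$, because $\int_A\rho_a^0\,da=\int_A\rho^1_a\,da=1$. Pair \eqref{eq:second} with $w^\beta\Lambda^{2m-2}p$ and integrate over time. If $\mu=0$, then $g=0$ and the left-hand side vanishes. If $\mu>0$, the test function equals $-\mu^{-1}\Lambda^{-2}g$, and the left-hand side is $\mu^{-1}\int\|\Lambda^{-1}g'\|_{L^2}^2\,dt\ge0$. Write $\dv(\bar\rho\nabla p)=\Delta p+\dv((\bar\rho-1)\nabla p)$ and recall that $H^{m-1}$ is an algebra. In both cases we obtain
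\begin{equation}\label{eq:pressure}
[p]\le C\Big(\int_0^1w^\beta\|S\|_{H^m}^2\,dt\Big)^{1/2}+C\sup_t\|\bar\rho-1\|_{H^{m-1}}\,[p].
\end{equation}

By \eqref{eq:low}, $\|\bar\rho-1\|_{L^2}\le C\eps$. Interpolation with \eqref{eq:base} gives $\|\bar\rho-1\|_{H^{m-1}}\le C\eps^{1/m}$, so the last term in \eqref{eq:pressure} can be absorbed. Next, \eqref{eq:moser} and \eqref{eq:low} give
\[
\|S\|_{H^m}\le C\big(\eps^2\|\rho\|_m+\eps\|u\|_m\big).
\]
Moreover $\|u\|_m\le C\|u\|_0^{1-\beta}\|u\|_{s_0}^\beta$, so that
\[
\int_0^1w^\beta\|u\|_m^2\,dt\le C\eps^{2/s_0}\Big(\int_0^1w\|u\|_{s_0}^2\,dt\Big)^\beta\le C\eps^{2/s_0}.
\]
Thus $[p]\le C\eps^{1+1/s_0}$. This is less than $\eps/C_0$ if $c$ is small. Hence $\mu=0$ and $P_N\bar\rho=0$.

\emph{Step 3. Passage to the limit.} Denote the maximizer by $p_N$. Along a subsequence, $p_N\to p$ weakly in $\mathcal H$. By part 4 of Lemma \ref{lem:ode}, the flows $X^{p_N}$ and their time derivatives converge pointwise to $X=X^p$ and $\dot X$. By the uniform $C^2$ bounds they converge in $C^1(M)$ for each $t$ and almost every $a$. So the corresponding velocities and densities converge uniformly on $M$, and boundedly in $a$.

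The limit satisfies $P_N\bar\rho=0$ for every $N$, and it has the same total mass as $\vol$. Hence $\bar\rho=1$ and $X$ is a geodesic. Part 1 holds by construction. The estimate \eqref{eq:apriori} passes to the limit by lower semicontinuity and Fatou's lemma. Finally, \eqref{eq:second} becomes
\begin{equation}\label{eq:poisson}
\Delta p=-\dv\dv S .
\end{equation}
Therefore $\|p\|_{H^{s-1}}\le C_s(\|\rho\|_{s-1}+\|u\|_{s-1})$. The right-hand side is integrable in time, by the interpolation in Step 4 of Proposition \ref{prop:apriori}. This proves part 2.

\emph{Step 4. Minimality and stability.} Since $p$ has zero mean, the action of any relaxed flow $\mathbf P$ equals $\int\mathcal A_p\,d\mathbf P$. By part 3 of Lemma \ref{lem:ode}, this is at least the action of $X$. Equality holds only if $\mathbf P$-almost every path is $\Gamma_p(\cdot,\omega(0),\omega(1))$, and this condition determines $\mathbf P$. This proves part 3.

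For part 4 put $f(t)=\iint|X-\tilde X|^2\rho^0$. Apply \eqref{eq:calib} to $X$ with $y=\tilde X$, and to $\tilde X$ with $y=X$. The pressure terms integrate to zero, since both flows are incompressible. We get $f''\ge-2(\kappa+\tilde\kappa)f$. As $f(0)=0$ and $\mathcal G\le\frac14$, it follows that $\sup f\le f(1)+\frac12\sup f$.
\end{proof}

\begin{corollary}\label{cor:smooth}
In the setting of Theorem \ref{thm:main}, assume that $|\phi|_k+|\rho^0|_k<\infty$ for all $k$. Then $X_a$, $u_a$, $\rho_a$ and $p$ belong to $C^k([0,1]\times M)$ for $k\le c/\eps-C$.
\end{corollary}

\begin{proof}
Take the largest even $s\le c/\eps$ and put $j=s-d-3$. Then $p\in L^1(0,1;C^{j+1})$. By Lemma \ref{lem:ode}, $X_a,\dot X_a\in C([0,1];C^j)$. Hence $u_a,\rho_a\in C([0,1];H^{j-1})$, uniformly in $a$. By \eqref{eq:gf} and \eqref{eq:poisson}, each time derivative of $(u,\rho,p)$ costs one space derivative, as long as the Sobolev index stays above $d/2+1$. The Sobolev embedding and the equation $\dot X_a=u_a\circ X_a$ complete the proof.
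\end{proof}

\section{Limited smoothness of two-phase geodesics}\label{sec:two}

Let $M=\R/2\pi\mathbb Z$ and $A=\{1,2\}$, with equal weights. Call a smooth function $\psi\colon\R\to\R$ a \emph{profile} if $\psi_x$ is $2\pi$-periodic and $0<\psi_x<1$. Two profiles $\psi^0,\psi^1$ with periodic difference define an element of $\gdiff(M)$ by
\[
\rho^i=(2\psi^i_x,\;2-2\psi^i_x),\qquad\psi^1\circ\phi_1=\psi^0,\qquad(\id-\psi^1)\circ\phi_2=\id-\psi^0 .
\]
Fix $\psi^0$. Let $\mathcal U$ be a $C^{s_0}$-neighborhood of $\psi^0$ among such profiles, so small that $\phi_1,\phi_2$ are close to the identity of $\R$ and Theorem \ref{thm:main} applies.

\begin{theorem}\label{thm:sharp}
Let $\psi^1\in\mathcal U$ satisfy $\psi^1(0)=\psi^0(0)$ and $\lambda:=|\psi^1_x(0)-\psi^0_x(0)|>0$. Then there is an even integer $k$ with $2\le k\le\frac\pi{2\lambda}+2$ that has the following property. Among the endpoints
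\[
\psi^1+\alpha\,(1-\cos x)^{k/2}\in\mathcal U,\qquad\alpha\in\R,
\]
at most one has a shortest path whose pressure belongs to $C^{k+3}([0,1]\times M)$.
\end{theorem}

\begin{proof}
\emph{The scalar equation.} Suppose that a shortest path has $p\in C^{k+3}$. Then $X_1,X_2$ are of class $C^{k+2}$, by Lemma \ref{lem:ode} and \eqref{eq:newton}. Lift them to $\R$ and put
\[
\psi=\psi^0\circ X_1^{-1},\qquad\hat\psi=(\id-\psi^0)\circ X_2^{-1},\qquad r=\psi_x=\rho_1/2 .
\]
Then $\psi_t=-ru_1$, $\hat\psi_x=1-r$ and $\hat\psi_t=-(1-r)u_2$. So $x-\psi-\hat\psi$ depends only on $t$, and it vanishes at $t=0$ and $t=1$. Its derivative $ru_1+(1-r)u_2$ is the mean momentum, which is conserved. Hence it vanishes identically, and
\[
u_1=-\psi_t/r,\qquad u_2=\psi_t/(1-r).
\]
Set $\sigma(r)=r(1-r)$, $b=\sigma'/\sigma$ and $f=b^2+1/\sigma$. The difference of the two momentum equations is $\partial_t(\psi_t/\sigma)=\partial_x(\psi_t^2\sigma'/2\sigma^2)$, that is,
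\begin{equation}\label{eq:psi}
\psi_{tt}-2b(\psi_x)\,\psi_t\psi_{tx}+f(\psi_x)\,\psi_t^2\psi_{xx}=0 .
\end{equation}
Since $f>b^2$, this equation is degenerate elliptic.

The function $\psi(\cdot,0)$ takes equal values at $t=0$ and $t=1$, so $\psi_t(\cdot,0)$ has a zero. Equation \eqref{eq:psi} gives $|\psi_{tt}|\le\mathrm{const}\cdot|\psi_t|$, and therefore $\psi_t(\cdot,0)\equiv0$. Put $q(t)=\psi_x(t,0)$. The terms of order $x$ in \eqref{eq:psi} give $q''=2b(q)q'^2$, so $q'$ is a constant multiple of $\sigma(q)^2$. Thus $q$ runs monotonically, with $q'\ne0$, over the interval $I$ from $r_0=\psi^0_x(0)$ to $r_1=\psi^1_x(0)$.

\emph{The choice of $k$.} Consider the equations
\begin{equation}\label{eq:sturm}
g''(r)+\frac{j(j+1)}{r(1-r)}\,g(r)=0,\qquad g(r_0)=0 .
\end{equation}
Let $k$ be the least even $j\ge2$ for which the nontrivial solutions have a second zero in the closed interval $I$. The coefficient is at least $4j^2$, so by Sturm comparison every $j\ge\pi/(2\lambda)$ has this property. Hence $k\le\pi/(2\lambda)+2$.

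\emph{Comparison of two solutions.} Suppose that two values $\alpha<\tilde\alpha$ give solutions $\psi,\tilde\psi\in C^{k+2}$. Their difference $z=\tilde\psi-\psi$ is periodic in $x$ and nonnegative at $t=0$ and $t=1$. It solves a linear degenerate elliptic equation with bounded coefficients, no term of order zero, and coefficient $1$ in front of $z_{tt}$. The weak maximum principle, with the barrier $e^{\gamma t}$ for large $\gamma$, gives $z\ge0$.

Let $j$ be the least integer for which $h(t)=\partial_x^jz(t,0)/j!$ is not identically zero. We have $z(t,0)=0$ and $z(1,x)=(\tilde\alpha-\alpha)(1-\cos x)^{k/2}$, so $1\le j\le k$. Since $z\ge0$, the number $j$ is even and $h\ge0$. In particular both solutions have the same $q$.

Now use $\psi_t=q'x+O(x^2)$ and $z=hx^j+O(x^{j+1})$. The terms of order $x^j$ in the difference of the two equations \eqref{eq:psi} give
\[
h''-2(j+1)\,b\,q'h'+\big(j(j-1)f-2jb'\big)\,q'^2h=0,
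\]
where $b,b',f$ are evaluated at $q$. Substitute $h=\sigma(q)^jg(q)$. Using $q''=2bq'^2$ and $b'+b^2=-2/\sigma$, we find that $g$ solves \eqref{eq:sturm}. It is nontrivial and nonnegative on $I$.

If $j<k$, then $g(r_1)=0$, which contradicts the minimality of $k$. If $j=k$, then $g(r_1)>0$, so the second zero of $g$ is interior to $I$. This zero is simple, so $g$ changes sign there. This is again a contradiction.
\end{proof}

In particular, non-smooth shortest paths occur for a dense subset of the open set of those $\psi^1\in\mathcal U$ whose graph crosses the graph of $\psi^0$ transversally.

\begin{example}\label{ex}
Take $\psi^0=x/2$ and
\[
\psi^1=x/2+\lambda\sin x+\alpha\,(1-\cos x)^{k/2},
\]
where $\lambda$ is small, $k$ is given by Theorem \ref{thm:sharp}, and $\alpha$ is very small and not exceptional. These endpoints are real-analytic and tend to the identity in $C^\infty$ as $\lambda\to0$. They satisfy \eqref{eq:hyp} with a fixed $R$ and $\eps=C\lambda$. The pressure is not of class $C^j$ for $j\ge\pi/(2\lambda)+5$.

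The same example works on $M\times N$ for any closed manifold $N$, in particular on flat tori. Indeed, a relaxed flow with endpoints $\phi\times\id$ projects to a relaxed flow on $M$, and the projection lowers the action unless there is no motion along $N$. So the shortest path is $X\times\id$. This completes the proof of Theorem \ref{thm:B}.
\end{example}

\begin{remark}
Equation \eqref{eq:psi} is elliptic wherever $u_1\ne u_2$. This accounts both for the ill-posedness of the Cauchy problem and for the solvability of the two-point problem. The obstruction to smoothness comes from a line on which the two velocities agree.
\end{remark}

\section{Euler flows in thin domains}\label{sec:thin}

Let $Q=\T^d\times\T$, where $\T=\R/\mathbb Z$, with coordinates $(x,z)$. Give $Q$ the metric $dx^2+\nu^2dz^2$ with $0<\nu\le1$, and let $W=\operatorname{diag}(1,\dots,1,\nu)$. In this section norms, gradients and the Laplacian refer to the standard metric, and constants do not depend on $\nu$. A volume-preserving flow $\Phi^\nu$ is an Euler flow of the thin metric if $W^2\ddot\Phi^\nu=-\nabla P\circ\Phi^\nu$ for some function $P$.

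\begin{definition}
A \emph{hydrostatic flow} is a divergence-free field $U=(u,u^z)$ on $Q$ such that, with $D=\partial_t+U\cdot\nabla$,
\begin{equation}\label{eq:hydro}
Du=-\nabla_xp\quad\text{for some }p=p(t,x),\qquad\int_\T Du^z\,dz=0 .
\end{equation}
\end{definition}

The last condition holds for every Euler flow of the thin metric, since $\nu^2Du^z=-\partial_zP$. So it is necessary for a smooth limit of such flows. It is automatic under the usual assumption that $u$ is even and $u^z$ is odd in $z$.

\begin{theorem}\label{thm:thin}
Let $k>(d+3)/2$ be an integer. Let $U$ be a hydrostatic flow of class $C^{3k+2}$ on $[0,T_0]\times Q$, and let $\Phi$ be its Lagrangian flow. There are $T,C>0$ such that for all small $\nu$ the thin metric has an Euler flow $\Phi^\nu$ with velocity in $C([0,T];H^k)$, with $\Phi^\nu(0)=\Phi(0)$ and $\Phi^\nu(T)=\Phi(T)$, and with
\[
\sup_{t\le T}\|W(\Phi^\nu-\Phi)\|_{H^k}+\|W(\dot\Phi^\nu-\dot\Phi)\|_{L^2(0,T;H^k)}\le C\nu^2 .
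\]
\end{theorem}

\begin{proof}
Rescaling a short time interval to $[0,1]$, we may assume that
\[
\eps=\sup_t\big(\|U\|_{C^{3k}}+\|DU\|_{C^{k+1}}\big)
\]
is as small as we wish. Below, $\iint$ denotes the integral over $[0,1]\times Q$.

\emph{Step 1. The equation for the displacement.} As in \cite{FR}, we look for $\Phi^\nu=\Theta\circ\Phi$ with $\Theta=\id+\eta$. Let $\Y$ be the Banach space of fields $\eta$ with $\eta\circ\Phi\in H^1_0(0,1;H^k)$, normed by
\[
\|\eta\|_\Y=\|WD\eta\|_{L^2(0,1;H^k)} .
\]
Integration along trajectories gives $\sup_t\|W\eta\|_{H^k}\le C\|\eta\|_\Y$.

The pull-back by $\Theta$ of the velocity $1$-form of $\Phi^\nu$ is $\sum_iW_i^2\,D\Theta^i\,d\Theta^i$. So the Euler equation says that $\det\nabla\Theta=1$ and that
\begin{equation}\label{eq:kelvin}
(\partial_t+\mathcal L_U)\sum\nolimits_iW_i^2\,D\Theta^i\,d\Theta^i\quad\text{is exact}.
\end{equation}
Regard $b=W^2DU$ as a $1$-form. By \eqref{eq:hydro} we can write $Du^z=-\partial_zp_1$ with $p_1$ periodic. Then $b=-d(p+\nu^2p_1)+\nu^2\mathcal R$, where $\mathcal R=d_xp_1$ has no vertical component. Modulo exact forms, the expression in \eqref{eq:kelvin} equals
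\[
\nu^2\mathcal R+W^2D^2\eta-\sum\nolimits_i\eta^i\,db_i+(\partial_t+\mathcal L_U)\sigma,\qquad\sigma=\sum\nolimits_iW_i^2\,D\eta^i\,d\eta^i .
\]
Thus \eqref{eq:kelvin} means that, for all smooth divergence-free $\chi$ vanishing at $t=0$ and $t=1$,
\begin{equation}\label{eq:weak}
\mathcal B(\eta,\chi)=\iint\big(\nu^2\mathcal R\cdot\chi-\sigma\cdot(D\chi-\nabla_\chi U)\big).
\end{equation}
Here
\[
\mathcal B(\eta,\chi)=\iint\Big(WD\eta\cdot WD\chi+\sum\nolimits_{i,j}K_{ij}\,(W\eta)^i(W\chi)^j\Big),\qquad K_{ij}=\frac{W_i}{W_j}\,\partial_jDU^i .
\]
The entries $K_{ij}$ containing the factor $1/\nu$ vanish, because $\partial_zDu=0$. Hence $\|K\|_{C^k}\le C\eps$, uniformly in $\nu$.

\emph{Step 2. The linear problem.} We claim that for $f_0,f_1\in L^2(0,1;H^k)$ there is a unique divergence-free $\eta\in\Y$ with
\begin{equation}\label{eq:lin}
\mathcal B(\eta,\chi)=\iint(f_0\cdot W\chi+f_1\cdot WD\chi)
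\end{equation}
for all $\chi$ as above, and that $\|\eta\|_\Y\le C(\|f_0\|_{L^2H^k}+\|f_1\|_{L^2H^k})$.

The argument is of the type used for degenerate elliptic equations in \cite{KN}. Let $\Lambda=(1-\Delta)^{1/2}$, and use $\|\Lambda^k\cdot\|_{L^2}$ as the norm of $H^k$. The commutator $[D,\Lambda^{2k}]$ is a scalar differential operator of order $2k$, whose norm from $H^k$ to $H^{-k}$ is $O(\eps)$. Consider divergence-free trigonometric polynomials of bounded degree with coefficients in $H^1_0(0,1)$. This space is preserved by $\Lambda$, and on it
\[
\mathcal B(\eta,\Lambda^{2k}\eta)\ge(1-C\eps)\|\eta\|_\Y^2 .
\]
The right-hand side of \eqref{eq:lin}, evaluated on $\Lambda^{2k}\chi$, is at most $C(\|f_0\|_{L^2H^k}+\|f_1\|_{L^2H^k})\|\chi\|_\Y$. The Lax--Milgram lemma gives Galerkin solutions with the claimed bound, and we pass to a weak limit. For uniqueness take $f_0=f_1=0$ and $\chi=\eta$, which is allowed by density. Then $(1-C\eps)\iint|WD\eta|^2\le0$.

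\emph{Step 3. The fixed point.} Write $\det(I+\nabla\eta)=1+\dv\eta+\mathcal N(\eta)$. Here $\mathcal N$ is the sum of the principal minors of $\nabla\eta$ of order at least two, and it has zero mean. Each of its monomials contains at most one derivative of the vertical component of $\eta$. Put $E(\eta)=-\nabla\Delta^{-1}\mathcal N(\eta)$. The space $H^{k-1}$ is an algebra, $[D,\nabla]$ maps $H^k$ to $H^{k-1}$, and $[D,\nabla\Delta^{-1}]$ maps $H^{k-1}$ to $H^k$. Therefore
\[
\|E(\eta)\|_\Y\le C\nu^{-1}\|\eta\|_\Y^2\qquad\text{for }\|\eta\|_\Y\le1 .
\]

The field $D\chi-\nabla_\chi U=\partial_t\chi+[U,\chi]$ is divergence-free. So in \eqref{eq:weak} we may replace $\sigma$ by its Leray projection $\mathbb P\sigma$. Since $d\sigma=\sum_iW_i^2\,dD\eta^i\wedge d\eta^i$, this recovers one derivative:
\[
\|\mathbb P\sigma\|_{H^k}\le C\big(\|d\sigma\|_{H^{k-1}}+\|\sigma\|_{L^2}\big)\le C\|WD\eta\|_{H^k}\|W\eta\|_{H^k}.
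\]

Define $\mathcal T\eta=E(\eta)+\eta'$, where $\eta'$ is the divergence-free solution of
\[
\mathcal B(\eta',\chi)=-\mathcal B(E(\eta),\chi)+\iint\big(\nu^2\mathcal R\cdot\chi-\mathbb P\sigma\cdot(D\chi-\nabla_\chi U)\big).
\]
The right-hand side has the form \eqref{eq:lin}. Indeed $\mathcal R\cdot\chi=\mathcal R\cdot W\chi$, and the term with $\mathbb P\sigma$ costs one factor $\|W^{-1}\|=\nu^{-1}$. All nonlinear terms are multilinear in $\eta$. Hence on the unit ball of $\Y$
\[
\|\mathcal T\eta\|_\Y\le C\nu^2+C\nu^{-1}\|\eta\|_\Y^2,\qquad
\|\mathcal T\eta-\mathcal T\tilde\eta\|_\Y\le C\nu^{-1}(\|\eta\|_\Y+\|\tilde\eta\|_\Y)\|\eta-\tilde\eta\|_\Y .
\]
For small $\nu$, the map $\mathcal T$ is a contraction of the ball of radius $2C\nu^2$.

Its fixed point satisfies \eqref{eq:weak} and $\det\nabla\Theta=1$. Also $\|\eta\|_{C^1}=O(\nu)$, so $\Theta$ is a diffeomorphism. By \eqref{eq:kelvin}, the velocity $1$-form of $\Phi^\nu$ is transported by the flow modulo exact forms. Its differential lies in $H^{k-1}$ at almost every time, and is transported by $\Phi^\nu\in C([0,1];H^k)$. So the vorticity is continuous in time with values in $H^{k-1}$, and the velocity is continuous with values in $H^k$.
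\end{proof}

\begin{corollary}
Let $A=\T$, and let $(\rho_a,u_a,p)$ be a solution of \eqref{eq:gf} on $\T^d$ with $\rho_a>0$ that is smooth in $(t,x,a)$ and even in $a$. Then, on a short time interval, there are classical Euler flows on the standard torus $\T^{d+1}$ whose laws of trajectories converge to the law of $t\mapsto(X_a(t,x),z)$ under $\rho^0_a(x)\,dx\,da\,dz$.
\end{corollary}

\begin{proof}
We use the change of variables of \cite{Br08}. Put $Z=\int_0^a\rho_{a'}\,da'$ and
\[
U(t,x,Z)=\big(u_a,\ \partial_tZ+u_a\cdot\nabla_xZ\big).
\]
The continuity equation gives $\dv U=0$. The field $U$ has the parity described above, so it is a hydrostatic flow. Its trajectories preserve $a$ and project to those of $X_a$, and $dx\,dZ=\rho_a\,dx\,da$. Apply Theorem \ref{thm:thin} with $1/\nu$ an integer, and lift the flow from $\T^d\times\R/\nu\mathbb Z$ to its cover $\T^{d+1}$. The horizontal trajectories converge uniformly, and the vertical displacements are $O(\nu)$.
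\end{proof}

Only finitely many derivatives are used in this proof. So it applies to the geodesics of Theorem \ref{thm:main} when their endpoints are smooth in $(x,a)$, even in $a$, and sufficiently close. Note that Theorem \ref{thm:thin} does not prescribe the initial velocities of the Euler flows. These are selected by the endpoints, which is why the theorem is compatible with the instabilities of the Cauchy problem.

\section{Open problems}\label{sec:open}

Our results are local and require positive densities. They leave the following questions open.

\smallskip
-- Can the threshold $s>d/2+4$ in Theorem \ref{thm:main} be lowered to the Ebin--Marsden value $s>d/2+1$?

\smallskip
-- Our constants depend on a lower bound for the densities. It would be interesting to let the densities vanish, and so to approach classical vortex sheets.

\smallskip
-- Suppose that at each point the velocities of a continuum of phases are smoothly distributed over an open set. Is the shortest path between smooth nearby endpoints then of class $C^\infty$?

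\smallskip
-- Is there an analogue of Theorem \ref{thm:main} on the base of the groupoid, where only the densities $\rho^0$ and $\rho^1$ are prescribed, as in \cite{Br97}?

\end{document}
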